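# Singular sets and the global homeomorphism theorem for quasiconformal immersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$, no uniformly perfect set is removable for quasiconformal immersions. This applies to a segment and to Cantor sets of arbitrarily small Hausdorff dimension, although some sets of dimension $n$ are removable. We also prove a Zorich–Gromov global homeomorphism theorem for amenable manifolds with cocompact isometry group. Apart from Euclidean space and the cylinder, every quasiconformal immersion of such a manifold, into any target, is a covering map.

## 1 Introduction

Let $L$ and $N$ be connected Riemannian manifolds of dimension $n\ge3$. A *quasiconformal immersion* is a local homeomorphism which is $K$-quasiconformal near every point, for a fixed $K$. Given such a map $s:L\setminus\Lambda\to N$, with $\Lambda$ closed and nowhere dense, we ask how $s$ can behave near $\Lambda$. A point of $\Lambda$ is *essential* if $s$ has no limit there in the one-point compactification of $N$.

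The answer is known in two extreme situations.

- For conformal maps and $\mathcal H^{n-1}(\Lambda)=0$, Frances [Fr] proved that $s$ extends as an immersion wherever it extends continuously. He also proved that essential points force $N$ to be Kleinian, and $s$ to have dense image near them.
- For arbitrary $K$ and $\Lambda$ a point, Zorich proved that the singularity is removable or that $N$ is of Euclidean or Hopf type [Z3, Z4]. This belongs with his global homeomorphism theorem [Z1], which Gromov extended to conformally parabolic manifolds [Gr, Z3].

Zorich has asked how much larger than a point a removable set can be (see [Z2]). The winding map $(r,\theta,z)\mapsto(r,2\theta,z)$ rules out codimension two. The natural expectation is that smaller sets are removable, a segment in $\mathbf R^n$ with $n\ge4$ being the first test. A second question is whether the global homeomorphism theorem survives beyond the parabolic case.

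We show that the expectation is false, and that the second question has a positive answer for amenable manifolds with cocompact isometry group.

### 1.1 Non-removable singular sets

Manifolds are smooth, connected and of dimension $n\ge3$. We write $\mathbf S^n=\mathbf R^n\cup\{\infty\}$, and $\mathbf B$ for the closed unit ball. A compact nowhere dense set $\Lambda\subset\mathbf R^n$ is *removable* if, for every open $U\supset\Lambda$, every quasiconformal immersion $U\setminus\Lambda\to\mathbf S^n$ extends to a quasiconformal immersion of $U$.

A compact set $E$ with at least two points is *uniformly perfect* if there is $c>0$ such that, for $x\in E$ and $0<r\le\operatorname{diam}E$, some $y\in E$ satisfies $cr\le|x-y|\le r$. Nondegenerate continua and self-similar Cantor sets are examples.

**Theorem 1.1.** *Let $E\subset\operatorname{int}\mathbf B$ be uniformly perfect and let $\varepsilon>0$. Let $s_0$ be a smooth immersion of a neighborhood of $\partial\mathbf B$ into a Riemannian $n$-manifold $N$, with $s_0|_{\partial\mathbf B}$ null-homotopic. Then there are a Cantor set $\Lambda\subset E$ of Hausdorff dimension less than $\varepsilon$, and a smooth quasiconformal immersion $s:\mathbf B\setminus\Lambda\to N$ with relatively compact image, equal to $s_0$ near $\partial\mathbf B$. One can require either of the following:*

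1. *$s$ extends to a Hölder continuous map on $\mathbf B$;*
2. *the essential points are dense in $\Lambda$.*

**Corollary 1.2.**

1. *A compact nowhere dense set which contains a uniformly perfect set is never removable, even for bounded smooth immersions with a Hölder continuous extension. In particular a segment is not removable, in any dimension $n\ge3$.*
2. *Let $L$ be a closed manifold which is parallelizable off a point, for instance a closed orientable $3$-manifold. There is a Hölder map $L\to\mathbf R^n$ which is a quasiconformal immersion off a Cantor set of dimension less than $\varepsilon$.*
3. *For every $N$ there is a quasiconformal immersion $\mathbf S^n\setminus\Lambda\to N$, with $\dim_H\Lambda<\varepsilon$, which has essential points and takes its values in an arbitrarily small ball.*

Thus the conclusions of [Fr] recalled above all fail for quasiconformal immersions, already for Cantor sets of tiny dimension. The dimension cannot be lowered to zero, because such sets are removable for bounded quasiregular maps [Iw].

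### 1.2 Some large removable sets

Hausdorff dimension nevertheless does not decide removability. Call a compact set *lacunary* if, for every $T>1$, it is covered by finitely many balls $B(x_i,r_i)$ such that the balls $B(x_i,Tr_i)$ are disjoint and have radii less than $1/T$.

**Theorem 1.3.** *Lacunary sets are removable. In particular, $\mathbf R^n$ contains removable sets of Hausdorff dimension $n$.*

### 1.3 The global homeomorphism theorem for amenable manifolds

A Riemannian manifold $M$ is *cocompact* if its isometry group acts with compact quotient. It is *amenable* if a maximal separated net $X\subset M$ satisfies Følner's condition: for all $R,\delta>0$ there is a finite nonempty $A\subset X$ with at most $\delta|A|$ points within distance $R$ of $X\setminus A$. For a regular cover of a closed manifold, this means that the deck group is amenable.

**Theorem 1.4.** *Let $M$ be a cocompact amenable manifold which is not quasiconformally homeomorphic to $\mathbf R^n$ or to $\mathbf R^n\setminus\{0\}$. Then every quasiconformal immersion of $M$ into a Riemannian $n$-manifold $N$ is a covering map onto $N$.*

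No assumption is made on $N$. The two exceptions are the Euclidean and Hopf singularities of [Fr]. Amenability cannot be dropped, as the inclusion of hyperbolic space in $\mathbf S^n$ shows.

Non-abelian simply connected nilpotent groups and the group Sol are amenable and not conformally parabolic [VSC]. We therefore obtain:

**Corollary 1.5.** *Give one of these groups a left-invariant Riemannian metric. Then every quasiconformal immersion of it into a simply connected manifold is a surjective homeomorphism.*

### 1.4 Earlier work

Rickman [Ri] constructed Cantor sets of small dimension in $\mathbf R^3$ which are not removable for bounded quasiregular maps, a class in which branching is allowed. Theorem 1.1 gives such sets in all dimensions, without branching. For immersions, Apanasov [Ap] constructed barriers to extension in dimension three, and Zorich's note [Z5] gives a non-removable singularity. I could not consult that note, and I know of no earlier example of codimension greater than two.

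The holes of Section 2 are modelled on the wrinkles of Eliashberg and Mishachev [EM]. What is needed here in addition is a finite list of holes which reproduces itself up to similarity.

Goldman's theorem on closed conformally flat manifolds with nilpotent holonomy [Go] is a conformal, equivariant predecessor of Theorem 1.4. We borrow the use of maximal balls from Fried [Fri] and Kulkarni–Pinkall [KP], and the lifting of spherical caps from [Z1, MRV]. The flux inequality of Section 6.3 appears to be new.

We do not characterize removable sets, and we do not determine which non-amenable manifolds immerse quasiconformally in the sphere.

### 1.5 Organization of the paper

Section 2 realizes regular homotopies by immersions with standard holes. Section 3 iterates this to prove Theorem 1.1 and Corollary 1.2. Section 4 recalls the facts about quasiconformal immersions used in Sections 5 and 6, where Theorems 1.3 and 1.4 are proved. An elementary lemma is left to the Appendix.

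## 2 Immersions with holes

### 2.1 Germs and holes

A *germ* is the germ along $\partial\mathbf B$ of a smooth immersion into $\mathbf R^n$. Let $W$ be a compact oriented $n$-manifold. An *immersion with holes* from $W$ to $N$ consists of finitely many disjoint orientation-preserving embeddings $e_j:\mathbf B\to\operatorname{int}W$, and a smooth immersion $F$ of a neighborhood of $W\setminus\bigcup e_j(\operatorname{int}\mathbf B)$ into $N$.

The hole $e_j$ has *type* $\iota$ and *size* $\delta$ if $F\circ e_j=\kappa\circ(\delta\iota)$ near $\partial\mathbf B$. Here $\iota$ is a germ and $\kappa$ is a normal chart of $N$. When $N=\mathbf R^n$, the chart $\kappa$ is a Euclidean isometry.

An immersion of $\mathbf S^{n-1}\times[0,1]$ is a family of immersed spheres which always moves toward the same side. The next statement says that holes allow any motion.

**Proposition 2.1.** *There is a finite set $\mathcal D_0$ of germs, depending only on $n$, with the following property. Let $\Sigma=\mathbf S^{n-1}$, and let $\phi_t:\Sigma\to N$, $0\le t\le1$, be a regular homotopy with a continuous unit normal $\nu_t$. For $i=0,1$, let $G_i$ be an immersion of a neighborhood of $\Sigma\times\{i\}$ which extends $\phi_i$ and satisfies $\langle\partial_tG_i,\nu_i\rangle>0$.*

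*Then for every small enough $\delta$ there is an immersion with holes $\Sigma\times[0,1]\to N$, equal to $G_i$ near $\Sigma\times\{i\}$, whose holes have size $\delta$ and types in $\mathcal D_0$. There is at least one hole, and the charts $\kappa$ are centered on the hypersurfaces $\phi_t(\Sigma)$.*

**Proof:** Put $P_t(x,\tau)=\exp_{\phi_t(x)}(\tau\nu_t(x))$. This is an immersion for $|\tau|\le\tau_0$, with $\tau_0$ independent of $t$. All smallness requirements on $\delta$ below are uniform in $t$, by compactness.

*Step 1: moving backward.* Fix $t$, and give $\Sigma$ the metric induced by $\phi_t$. Let $(x_j)$ be a maximal $\delta/2$-separated set. Let $(\beta_j)$ be a partition of unity with $\beta_j$ supported in the disc $D_j$ of center $x_j$ and radius $\delta$.

For small $\delta$ we can arrange that the derivatives of order $k\le2$ of $\beta_j$ are at most $C_n\delta^{-k}$. We can also color the indices by $c(j)\in\{1,\dots,m\}$, with $m$ depending only on $n$, so that points of the same color are more than $8\delta$ apart.

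Fix a smooth function $\chi:\mathbf R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $T=10(m+1)$, and define on $\Sigma\times[0,T]$
$$h(x,z)=z-(T+2)\sum_j\beta_j(x)\,\chi\big(z-10c(j)\big),\qquad F(x,z)=P_t\big(x,\delta h(x,z)\big).$$
Then $h=z$ near $z=0$, and $h=z-T-2$ near $z=T$. So $F$ begins at $\phi_t$ and ends at $P_t(\cdot,-2\delta)$. Outside the boxes
$$Z_j=D_j\times[10c(j)-1,\,10c(j)+1]$$
we have $\partial_zh=1$, so $F$ is an immersion there.

*Step 2: the holes.* Write $\xi=(y,\zeta)\in\mathbf R^{n-1}\times\mathbf R$. Using an orthonormal frame of the appropriate orientation at $x_j$, put
$$e_j(\xi)=\big(\exp_{x_j}(\delta y),\,10c(j)+\zeta\big),\qquad|\xi|\le4.$$
These embedded balls are disjoint, and $Z_j\subset e_j\{|\xi|<2\}$. So the image under $e_j$ of the shell $A=\{2\le|\xi|\le4\}$ meets no box.

Let $\mathcal K$ be the set of maps $A\to\mathbf R^n$ of the form $(y,\zeta)\mapsto(y,k(y,\zeta))$, where $k$ is smooth, $\partial_\zeta k=1$ and $\|k\|_{C^2}\le C_n'$. For a suitable dimensional constant $C_n'$, each map $(y,h\circ e_j)$ belongs to $\mathcal K$.

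Let $\kappa_j$ be the normal chart at $\phi_t(x_j)$ given by the image of our frame and by $\nu_t$. Then on $A$,
$$\big\|\delta^{-1}\kappa_j^{-1}\circ F\circ e_j-(y,h\circ e_j)\big\|_{C^1}=O(\delta).\tag{1}$$

Fix a cutoff function $\theta$ equal to $0$ for $|\xi|\le7/2$ and to $1$ near $|\xi|=4$. The maps in $\mathcal K$ have Jacobian $1$ and uniformly bounded differential. Hence there is $\eta>0$, depending only on $n$, such that $\iota+\theta(G-\iota)$ is an immersion whenever $\iota\in\mathcal K$ and $\|G-\iota\|_{C^1}<\eta$.

By Ascoli's theorem, $\mathcal K$ has a finite subset $\mathcal K_0$ which is $\eta/2$-dense in the $C^1$ norm. By (1), for small $\delta$ we can modify $F$ on $e_j(A)$, keeping it an immersion, so that $F\circ e_j=\kappa_j\circ(\delta\iota)$ near $|\xi|=3$ for some $\iota\in\mathcal K_0$. We take $e_j\{|\xi|\le3\}$ as a hole. The set $\mathcal D_0$ consists of the germs $\xi\mapsto\iota(3\xi)$, $\iota\in\mathcal K_0$.

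*Step 3: moving forward.* Now fix $\delta$. If $t'$ is close enough to $t$, then $\phi_{t'}=P_t\circ(a,b)$, where $a$ is a diffeomorphism of $\Sigma$ which is $C^1$-close to the identity, and $|b|<\delta$. The region
$$\{(x,\tau):-2\delta\le\tau\le b(a^{-1}(x))\}$$
is a product, and $P_t$ immerses it. Since $a$ is isotopic to the identity, we can parametrize this product so that it goes from $P_t(\cdot,-2\delta)$ to $\phi_{t'}$.

Stacking it on the layer of Step 1 gives an immersion with holes which goes from $\phi_t$ to $\phi_{t'}$, and moves toward the positive side at both ends. Finitely many such layers lead from $\phi_0$ to $\phi_1$. At each junction, the adjacent layers are collars of one immersed hypersurface, on opposite sides of it. By uniqueness of collars, a reparametrization near the junction makes the map smooth. In the same way we make it equal to $G_0$ and $G_1$ near the two ends. ♢

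### 2.2 Filling a hole

**Lemma 2.2.** *Let $\iota$ be any germ and let $\lambda\in\{\frac12,1\}$. There is an immersion with holes $F_\iota:\mathbf B\to\mathbf R^n$, equal to $\iota$ near $\partial\mathbf B$, with at least two holes, such that:*

1. *for one hole $e_0$, called central, $F_\iota\circ e_0=\lambda\iota$ near $\partial\mathbf B$;*
2. *for every other hole, $F_\iota\circ e_j=S_j\circ\iota_j$ near $\partial\mathbf B$, where $\iota_j\in\mathcal D_0$ and $S_j$ is a similarity of ratio at most $\frac12$.*

**Proof:** Put $e_0(\xi)=\xi/2$, and identify the shell $\{\frac12\le|\xi|\le1\}$ with $\Sigma\times[0,1]$, with $t$ increasing inward. Apply Proposition 2.1 to $\phi_t=(1-t+t\lambda)\,\iota|_{\partial\mathbf B}$, with $G_0=\iota$, $G_1(\xi)=\lambda\iota(2\xi)$ and $\delta\le\frac12$. ♢

## 3 Proof of the extension theorem

### 3.1 The first generation

Let $\kappa_*:\mathbf R^n\to N$ be a smooth embedding. A null-homotopy of $s_0|_{\partial\mathbf B}$ is covered by a homotopy of injective bundle maps. By the Smale–Hirsch classification of immersions in positive codimension [H1], the sphere $s_0|_{\partial\mathbf B}$ is therefore regularly homotopic to an immersed sphere in $\kappa_*(\mathbf R^n)$. Carry the inward co-orientation along this homotopy, and thicken the final sphere to $\kappa_*\circ\iota_*$, where $\iota_*$ is a germ with that co-orientation.

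Put $\mathcal D=\mathcal D_0\cup\{\iota_*\}$. Take $\lambda=\frac12$ for assertion 1 of the theorem and $\lambda=1$ for assertion 2. For each $\iota\in\mathcal D$, fix a filling $F_\iota$ given by Lemma 2.2. Let $p$ bound the number of holes of these fillings, and let $\Theta$ bound all the quantities $|F_\iota|$ and $|S_j(0)|$.

Proposition 2.1, applied to our regular homotopy, gives an immersion with holes $\mathbf B\to N$ equal to $s_0$ near $\partial\mathbf B$. One hole carries $\kappa_*\circ\iota_*$, and the others have size $\delta$ and types in $\mathcal D_0$. We take $\delta$ so small that the normal charts involved are embeddings on balls of radius $3\Theta\delta$.

Finite families of disjoint oriented discs in a connected manifold are ambient isotopic [Pa]. We may therefore assume that each hole is a small round ball $\overline B(x,r)$ with $x\in E$, parametrized by $\xi\mapsto x+r\xi$. It remains to fill each of these holes, working in its chart.

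### 3.2 The iteration

The following lemma is proved in the Appendix.

**Lemma 3.1.** *For every small enough $a>0$ there is a constant $C$ with the following property. Let $x\in E$, $0<r\le\operatorname{diam}E$, and $\iota\in\mathcal D$, and let $e_j$ be the holes of $F_\iota$. There are disjoint balls $\overline B(y_j,ar)\subset B(x,r)$ with $y_j\in E$, and a diffeomorphism $\Psi:\overline B(x,r)\to\mathbf B$, such that:*

1. *$\xi\mapsto\Psi(x+r\xi)$ is $C$-bi-Lipschitz and is the identity near $\partial\mathbf B$;*
2. *$\Psi(y_j+ar\xi)=e_j(\xi)$ for $\xi$ in a neighborhood of $\mathbf B$.*

Fix such an $a$ with $\log p/\log(1/a)<\varepsilon$. Suppose that $\overline B(x,r)$ is a hole, and that $s(x+r\xi)=S(\iota(\xi))$ near $\partial\mathbf B$, with $\iota\in\mathcal D$ and $S$ a similarity. We set
$$s=S\circ F_\iota\circ\Psi\qquad\text{on }\ \overline B(x,r)\setminus\textstyle\bigcup_jB(y_j,ar).$$
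This extends $s$ smoothly. The balls $\overline B(y_j,ar)$ are holes of the same kind, so we can continue indefinitely.

The points which lie in a hole of every generation form a Cantor set $\Lambda\subset E$, of dimension at most $\log p/\log(1/a)$. The map $s$ is a smooth immersion off $\Lambda$. Its dilatation is bounded, because there are finitely many maps $F_\iota$, the maps $\Psi$ are uniformly bi-Lipschitz after rescaling, and the maps $S$ are similarities.

Consider a hole whose similarity $S$ has ratio $\sigma$. Passing to its central hole leaves $S(0)$ unchanged and does not increase the ratio. Passing to another hole moves $S(0)$ by at most $\Theta\sigma$ and at least halves the ratio. Summing a geometric series, we get
$$|s-S(0)|\le2\Theta\sigma\quad\text{throughout the hole.}\tag{2}$$
So $s$ stays in a compact part of the chart, where the chart is bi-Lipschitz. Thus $s:\mathbf B\setminus\Lambda\to N$ is a quasiconformal immersion with relatively compact image.

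Suppose $\lambda=\frac12$. Holes of generation $k$ have radius comparable to $a^k$, and by (2) the oscillation of $s$ on them is $O(2^{-k})$. Outside them, $|Ds|=O((2a)^{-k})$. A segment of length $a^k$ meets a bounded number of these holes, so $s$ oscillates by $O(2^{-k})$ on it. Hence $s$ has a Hölder continuous extension.

Suppose $\lambda=1$. Starting from any hole, pass repeatedly to the central hole. These balls shrink to a point of $\Lambda$, and their boundaries all have the same image $S(\iota(\partial\mathbf B))$. That point is essential, and such points are dense in $\Lambda$. This proves Theorem 1.1. ♢

### 3.3 Proof of Corollary 1.2

Let $F$ be compact and nowhere dense, and let $E\subset F$ be uniformly perfect. We may assume $F\subset\operatorname{int}\mathbf B$. Apply Theorem 1.1(1) to $s_0(x)=x/|x|^2$, and use the same formula outside $\mathbf B$. We obtain a Hölder map $s:\mathbf S^n\to\mathbf R^n$ which is a quasiconformal immersion off $E$. An extension of $s$ across $F$ as an immersion would coincide with $s$, by continuity. But no map $\mathbf S^n\to\mathbf R^n$ is open. This proves the first point.

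For the second, the open parallelizable manifold $L\setminus\{x\}$ immerses in $\mathbf R^n$ [H2]. Apply Theorem 1.1(1) in a ball around $x$.

For the third, use Theorem 1.1(2) in the construction of the first point. Then compose with an embedding of $\mathbf R^n$ into a small ball of $N$. ♢

## 4 Background on quasiconformal immersions

The *capacity* of a compact set $C\subset M$ is the infimum of $\int|\nabla u|^n$ over compactly supported functions with $u\ge1$ on $C$. A noncompact manifold is *parabolic* if all these capacities vanish, and *hyperbolic* otherwise. This dichotomy is quasiconformally invariant.

**Fact 4.1** ([MRV], and [MS] for values in $\mathbf S^n$). *There is $\psi=\psi(n,K)>0$ such that every $K$-quasiconformal immersion $B(0,1)\to\mathbf S^n$ is injective on $B(0,\psi)$.*

**Fact 4.2** ([Gr, Z3]). *A quasiconformal immersion of a parabolic manifold into a simply connected manifold is injective, and the omitted set has Hausdorff dimension zero.*

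**Fact 4.3** ([Ge]). *Let $h$ be a $K$-quasiconformal embedding of $\{a<|x|<b\}$ in $\mathbf S^n$, and let $a<\rho<b$. The restriction of $h$ to $\{\rho\le|x|<b\}$ extends to a $K'$-quasiconformal embedding of $\{|x|<b\}$, with $K'$ depending only on $n,K,a,b,\rho$.*

**Fact 4.4** ([Fe]). *On a hyperbolic manifold, the infimum of the capacities of the continua containing two given points is a distance, and it defines the topology.*

**Lemma 4.5.** *Let $M_j\subset M$ be open sets such that each compact set lies in all but finitely many of them. Let $s_j:M_j\to\mathbf S^n$ be $K$-quasiconformal immersions. There are similarities $T_j$ such that a subsequence of $T_j\circ s_j$ converges locally uniformly to a quasiconformal immersion $M\to\mathbf S^n$. If $s_j$ is independent of $j$ on some open set, one can take $T_j=\mathrm{id}$.*

**Proof:** By Fact 4.1, each point has a neighborhood on which $s_j$ is injective for all large $j$. Choose three points in one such neighborhood. Every Möbius transformation is a similarity followed by a rotation of the sphere, so we can choose $T_j$ such that the images of these points stay uniformly apart.

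A sequence of $K$-quasiconformal embeddings of a ball which keeps three points apart has a subsequence converging to a quasiconformal embedding [Vä, §§19–21]. Convergence on one ball keeps three points of any overlapping ball apart. We conclude by connectedness and a diagonal argument. ♢

In this situation the local inverses converge as well [Vä, §21].

## 5 Proof of Theorem 1.3

We first claim that there is $T_0=T_0(n,K)$ such that every $K$-quasiconformal immersion of $\{1/T_0<|x|<T_0\}$ into $\mathbf S^n$ is injective on $\{\frac12<|x|<2\}$. Otherwise Lemma 4.5 produces a limit immersion of $\mathbf R^n\setminus\{0\}$. Pairs of distinct points with the same image stay a definite distance apart, by Fact 4.1. So the limit is not injective, contrary to Fact 4.2.

Let $\Lambda$ be lacunary, and let $s:U\setminus\Lambda\to\mathbf S^n$ be a $K$-quasiconformal immersion, with $U$ connected. For large $T$, take balls $B(x_i,r_i)$ as in the definition, each meeting $\Lambda$. The shells $\{r_i<|x-x_i|<Tr_i\}$ avoid $\Lambda$.

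By the claim and Fact 4.3, we can replace $s$ on each ball $B(x_i,\sqrt T\,r_i)$ by a $K'$-quasiconformal embedding, with $K'$ independent of $T$. This gives $K'$-quasiconformal immersions of $U$ which equal $s$ outside the $2/T$-neighborhood of $\Lambda$. By Lemma 4.5, a subsequence converges to an extension of $s$.

For an example, start from the unit cube. At step $k$, divide each cube into $2^n$ equal cubes, except when $k=2^j$. In that case, replace each cube by the concentric cube which is $j$ times smaller. The exceptional steps make the limit set lacunary. After $k$ steps there are $2^{nk-o(k)}$ cubes of side $2^{-k+o(k)}$, so the mass distribution principle gives dimension $n$. ♢

## 6 Proof of the global homeomorphism theorem

In this section $M$ is cocompact and noncompact, the compact case of Theorem 1.4 being trivial. In particular $M$ is complete and has bounded geometry. An *inverse branch* of $s$ is a continuous map $h$ with $s\circ h=\mathrm{id}$.

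### 6.1 Reduction to the sphere

**Proposition 6.1.** *If some quasiconformal immersion $s:M\to N$ is not a covering map onto $N$, then $M$ admits a quasiconformal immersion into $\mathbf S^n$.*

**Proof:** By cocompactness and Lemma 4.5, it suffices to find, for each $R$, a ball of radius $R$ with a $K'$-quasiconformal immersion into $\mathbf S^n$, where $K'$ does not depend on $R$.

Path lifting fails for $s$. So there is a path $\gamma:[0,1)\to M$ leaving every compact set, with $s(\gamma(t))\to q\in N$. Identify a neighborhood of $q$ with $\{|y|<2\}$ by a bi-Lipschitz chart centered at $q$. Fix $\epsilon$ smaller than the injectivity radius of $M$.

Given a small $a>0$, choose $x$ on $\gamma$ such that the rest of $\gamma$ is mapped into $\{|y|<a\}$. Give
$$V=B(x,R+\epsilon)\cap s^{-1}\{|y|<1\}$$
the flat metric pulled back by $s$, and let $w=\|(Ds)^{-1}\|$. By quasiconformality, $\int_Vw^n\le C_R$, with $C_R$ independent of $a$. By Fubini's theorem there is $\rho\in(a,1)$ such that the inverse branches are of class $W^{1,n}$ on $\Sigma=V\cap\{|s|=\rho\}$, and
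$$\rho\int_\Sigma w^n\le C_R/\log(1/a).\tag{3}$$
On every cap $D$ of the sphere $S_\rho=\{|y|=\rho\}$, continuous Sobolev functions satisfy $(\operatorname{osc}_Du)^n\le C_n\,\rho\int_D|\nabla u|^n$ (see [Vä, Theorem 10.2]).

Let $z\in\Sigma\cap B(x,R)$. Consider the largest open cap $D$ centered at $s(z)$ which carries an inverse branch $h$ through $z$ with values in $B(z,\epsilon)$. If $a$ is small, then (3) and the inequality on caps give $h(D)\subset B(z,\epsilon/2)$.

At a boundary point of $D$, the cluster set of $h$ is connected (here we use $n\ge3$) and lies in a discrete fiber. So $h$ extends to $\overline D$, and then to a neighborhood of it. By maximality, $h$ is defined on all of $S_\rho$, and hence on a thin shell around it. Thus the component of $\Sigma$ through $z$ is an embedded sphere $h(S_\rho)$, which bounds a domain $\Delta\subset B(z,\epsilon)$. We have $x\notin\Delta$, because the rest of $\gamma$ is unbounded and misses $\Sigma$.

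If $\Sigma$ does not meet $B(x,R)$, then $s$ maps this ball into the chart, and we are done.

Otherwise, follow a path from $x$ to its first point on $\Sigma$. It reaches a sphere $\partial\Delta$ from outside, so $s$ maps the outer side of $\partial\Delta$ into $\{|y|<\rho\}$. Gluing $\{|y|\le\rho\}$ to $\overline\Delta$ along $h$ gives a closed manifold with a local homeomorphism to $N$. By Fact 4.3 applied to $h$, this manifold is quasiconformally homeomorphic to $\mathbf S^n$. It is therefore the universal cover of $N$, and we fix one such homeomorphism for all $R$.

Now follow a loop in $B(x,R)$ based at $x$. Each time it reaches a new sphere $\partial\Delta$, it does so from outside. Replace the portion up to its last point in $\overline\Delta$ by a path in $\partial\Delta$. This does not change its homotopy class in $M$. After finitely many replacements, the loop is mapped into $\{|y|\le\rho\}$. So $s|_{B(x,R)}$ lifts to the universal cover of $N$, which gives the required immersion. ♢

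### 6.2 A measure attached to an immersion in the sphere

Until Section 6.4, we assume that $M$ is hyperbolic and that $s:M\to\mathbf S^n$ is a $K$-quasiconformal immersion.

**Lemma 6.2.** *For every $\epsilon>0$ there is $\theta>0$ such that every $K$-quasiconformal embedding $h:B(y,\rho)\to M$ satisfies $\operatorname{diam}h(B(y,\theta\rho))<\epsilon$.*

**Proof:** The capacity of $h(\overline B(y,\theta\rho))$ is at most $C_nK(\log1/\theta)^{1-n}$. By Fact 4.4 and cocompactness, continua of diameter at least $\epsilon$ have capacity bounded below. ♢

Let $M'=M\setminus s^{-1}(\infty)$. This is a connected manifold, on which we use $y=s(x)$ as a flat local coordinate. For $x\in M'$, let $r(x)=r_s(x)$ be the radius of the largest Euclidean ball centered at $s(x)$ which carries an inverse branch through $x$. It is finite by Lemma 6.2, and it is $1$-Lipschitz in the coordinate $y$.

Let $\Omega$ be the union of the balls containing $s(x)$ to which this branch extends. The extensions agree, because intersections of balls are convex. If $|y-s(x)|<r(x)/2$, the maximal ball centered at $y$ contains $s(x)$. Hence $r=\operatorname{dist}(y,\mathbf R^n\setminus\Omega)$ near $x$.

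It follows that $|\nabla r|=1$ almost everywhere. It also follows that $r^2-|y|^2$ is locally concave, being an infimum of affine functions. Therefore
$$\mu_s=-\operatorname{div}\big(r^{1-n}\nabla r\big)=-\tfrac12\,r^{-n}\,\Delta\big(r^2-|y|^2\big)\tag{4}$$
is a nonnegative measure on $M'$. It does not change when $s$ is composed with a similarity. The same is true of the integrals $\int r^{1-n}|\nabla\eta|\,dy$ below.

### 6.3 The flux inequality

**Lemma 6.3.** *Let $\eta\ge0$ have compact support in $M$, and be locally Lipschitz for the spherical metric pulled back by $s$. Then*
$$\int\eta\,d\mu_s\le\int_{M'}r^{1-n}|\nabla\eta|\,dy.$$

**Proof:** If the support lies in $M'$, this follows from (4). It remains to treat the finitely many poles in the support. Near a pole there is an inverse branch on a set $\{|z|>\rho_0\}$.

We claim that $r(ty)\ge r(y)$ there, for $|y|>\rho_0$ and $t>1$. The union of $B(y,r(y))$ and $\{|z|>\rho_0\}$ carries a branch, because their intersection is connected. This union contains $B(ty,r(y))$, since $|z-y|\le|z-ty|$ when $|z|\le\rho_0$. This proves the claim, and so $\langle\nabla r,y\rangle\ge0$ near the pole.

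Multiply $\eta$, near each pole, by a cutoff $\chi_k(|y|)$ which decreases from $1$ to $0$ on $[k,k+1]$. The additional term $\eta\,r^{1-n}\langle\nabla r,\nabla\chi_k\rangle$ in the integration by parts is nonpositive. Let $k\to\infty$. ♢

**Lemma 6.4.** *There are $\epsilon>0$ and $C$ such that, for every $x\in M$, there is a function $\eta_x:M\to[0,1]$ as in Lemma 6.3 with*
$$\eta_x=1\ \text{on }B(x,\epsilon),\qquad\operatorname{supp}\eta_x\subset\overline B(x,2\epsilon),\qquad\int r^{1-n}|\nabla\eta_x|\,dy\le C.$$

**Proof:** By Fact 4.1, choose $\epsilon$ such that $s$ is injective on all balls of radius $4\epsilon$. There is then $c>0$ with the following property. For each $x$, after composing $s$ with a similarity, the spherical $c$-neighborhood of $s(B(x,k\epsilon))$ lies in $s(B(x,(k+1)\epsilon))$ for $k=1,2$. Indeed, along any sequence of points $x$, cocompactness and Lemma 4.5 give a subsequence on which the normalized maps converge to an embedding of a ball of radius $4\epsilon$.

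Let $\vartheta=(1-d/c)^+$, where $d$ is the spherical distance to $s(B(x,\epsilon))$. Put $\eta_x=\vartheta\circ s$ on $B(x,3\epsilon)$, and $\eta_x=0$ elsewhere. Then $|\nabla\eta_x|\le C(1+|y|)^{-2}$.

On $B(x,2\epsilon)$, the spherical ball of radius $c$ about $y$ carries an inverse branch, so $r\ge c'(1+|y|)$. The integral is thus at most $C\int_{\mathbf R^n}(1+|y|)^{-n-1}dy$. ♢

**Lemma 6.5.** *If $M$ is amenable, then $\inf_x\mu_s(B(x,R))=0$ for every $R$.*

**Proof:** Let $X$ be a maximal $\epsilon$-separated set, and let $0<\delta<\frac12$. Choose a finite set $A\subset X$ with at most $\delta|A|$ points within distance $R+3\epsilon$ of $X\setminus A$. Put $\eta=\max_{x\in A}\eta_x$.

Almost every point where $\nabla\eta\ne0$ is within $\epsilon$ of $X\setminus A$. At such a point $\nabla\eta=\nabla\eta_x$, for some $x\in A$ within $3\epsilon$ of $X\setminus A$. Lemmas 6.3 and 6.4 therefore give
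$$\int\eta\,d\mu_s\le C\delta|A|.$$
For at least half of the points $x\in A$, we have $\eta=1$ on $B(x,R)$. These balls overlap at most $C_R$ times. So one of them has measure at most $2CC_R\delta$, and $\delta$ is arbitrary. ♢

### 6.4 End of the proof of Theorem 1.4

**Proposition 6.6.** *A cocompact, amenable, hyperbolic manifold has no quasiconformal immersion into $\mathbf S^n$.*

**Proof:** Suppose that $s$ is one. Use Lemma 6.5, cocompactness and Lemma 4.5. They give maps $s_j=T_j\circ s\circ g_j$, with $g_j$ an isometry and $T_j$ a similarity, which converge to a quasiconformal immersion $s_\infty$, and for which $\mu_{s_j}\to0$ on compact sets. Let $M'_\infty=M\setminus s_\infty^{-1}(\infty)$.

The local inverses of $s_j$ converge to those of $s_\infty$. In these coordinates, the functions $r_{s_j}$ are $1$-Lipschitz and locally bounded below by positive constants.

They also satisfy $\limsup r_{s_j}\le r_{s_\infty}$. Indeed, by Lemma 6.2 and Ascoli's theorem, inverse branches of $s_j$ through a given point, on balls of a fixed radius, subconverge to an inverse branch of $s_\infty$. So a subsequence of $r_{s_j}$ converges locally uniformly on $M'_\infty$ to a function $r_*$ with
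$$0<r_*\le r_{s_\infty}.$$

By (4), the concave function $r_*^2-|y|^2$ has zero Laplacian, so it is locally affine. Gradients of convergent concave functions converge almost everywhere, so $|\nabla r_*|=1$. These two facts give $r_*=|y-p|$. The point $p\in\mathbf R^n$ is locally constant, hence constant.

Thus $s_\infty$ omits $p$, and each $x\in M'_\infty$ has an inverse branch on the ball of center $s_\infty(x)$ and radius $|s_\infty(x)-p|$. So $s_\infty:M'_\infty\to\mathbf R^n\setminus\{p\}$ lifts paths and is a covering. Since $n\ge3$, it is a homeomorphism.

A local homeomorphism which is injective on a dense open set is injective. Hence $M$ is quasiconformally homeomorphic to $\mathbf R^n\setminus\{p\}$ or to $\mathbf S^n\setminus\{p\}$. Both are parabolic, which is a contradiction. ♢

Now let $M$ be cocompact and amenable, and suppose that some quasiconformal immersion $M\to N$ is not a covering map onto $N$. By Proposition 6.1, $M$ immerses quasiconformally in $\mathbf S^n$. By Proposition 6.6, $M$ is parabolic. By Fact 4.2, it is quasiconformally homeomorphic to $\mathbf S^n\setminus F$, where $F$ is closed and has Hausdorff dimension zero.

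The set $F$ is then the space of ends of $M$. It is standard that a cocompact space with three or more ends is not amenable (compare [SW]). So $F$ consists of one or two points, and $M$ is one of the two exceptions of Theorem 1.4. ♢

## 7 Appendix: proof of Lemma 3.1

Let $c$ be the uniform perfectness constant of $E$, and put $\rho_j=\frac r2(c/2)^j$. For $0\le j<p$, choose $y_j\in E$ with $c\rho_j\le|y_j-x|\le\rho_j$. These points lie in $\overline B(x,r/2)$ and are at least $\rho_p$ apart. Take $a\le\frac18(c/2)^p$, and keep as many points as $F_\iota$ has holes.

After rescaling $\overline B(x,r)$ to $\mathbf B$, our points belong to the compact space of $4a$-separated configurations in $\overline B(0,\frac12)$. For each configuration, the disc theorem [Pa] gives a diffeomorphism $\Psi$ of $\mathbf B$ which is the identity near the boundary and has property 2.

The same $\Psi$ serves for all nearby configurations, after precomposition with a diffeomorphism which is $C^1$-close to the identity and translates the small balls. By compactness, and since $\mathcal D$ is finite, the bi-Lipschitz constants can be bounded uniformly. ♢

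## References

[Ap] B. N. Apanasov, Topological barriers for locally homeomorphic quasiregular mappings in 3-space, *Ann. Acad. Sci. Fenn. Math.* 43 (2018), 579–596.

[EM] Y. Eliashberg, N. Mishachev, Wrinkling of smooth mappings and its applications I, *Invent. Math.* 130 (1997), 345–369.

[Fe] J. Ferrand, Conformal capacities and conformally invariant functions on Riemannian manifolds, *Geom. Dedicata* 61 (1996), 103–120.

[Fr] C. Frances, Removable and essential singular sets for higher dimensional conformal maps, arXiv:1110.0898.

[Fri] D. Fried, Closed similarity manifolds, *Comment. Math. Helv.* 55 (1980), 576–582.

[Ge] F. W. Gehring, Extension theorems for quasiconformal mappings in $n$-space, *J. Analyse Math.* 19 (1967), 149–169.

[Go] W. M. Goldman, Conformally flat manifolds with nilpotent holonomy and the uniformization problem for 3-manifolds, *Trans. Amer. Math. Soc.* 278 (1983), 573–583.

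[Gr] M. Gromov, Hyperbolic manifolds, groups and actions, *Ann. of Math. Studies* 97 (1981), 183–213.

[H1] M. W. Hirsch, Immersions of manifolds, *Trans. Amer. Math. Soc.* 93 (1959), 242–276.

[H2] M. W. Hirsch, On imbedding differentiable manifolds in Euclidean space, *Ann. of Math.* 73 (1961), 566–571.

[Iw] T. Iwaniec, $p$-harmonic tensors and quasiregular mappings, *Ann. of Math.* 136 (1992), 589–624.

[KP] R. Kulkarni, U. Pinkall, A canonical metric for Möbius structures and its applications, *Math. Z.* 216 (1994), 89–129.

[MRV] O. Martio, S. Rickman, J. Väisälä, Topological and metric properties of quasiregular mappings, *Ann. Acad. Sci. Fenn. A I* 488 (1971).

[MS] O. Martio, U. Srebro, Universal radius of injectivity for locally quasiconformal mappings, *Israel J. Math.* 29 (1978), 17–23.

[Pa] R. S. Palais, Extending diffeomorphisms, *Proc. Amer. Math. Soc.* 11 (1960), 274–277.

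[Ri] S. Rickman, Nonremovable Cantor sets for bounded quasiregular mappings, *Ann. Acad. Sci. Fenn. A I Math.* 20 (1995), 155–165.

[SW] P. M. Soardi, W. Woess, Amenability, unimodularity, and the spectral radius of random walks on infinite graphs, *Math. Z.* 205 (1990), 471–486.

[Vä] J. Väisälä, *Lectures on $n$-dimensional quasiconformal mappings*, Lecture Notes in Math. 229, Springer, 1971.

[VSC] N. Varopoulos, L. Saloff-Coste, T. Coulhon, *Analysis and geometry on groups*, Cambridge Univ. Press, 1992.

[Z1] V. A. Zorich, The theorem of M. A. Lavrent'ev on quasiconformal space mappings, *Mat. Sb.* 74 (1967), 417–433.

[Z2] V. A. Zorich, The global homeomorphism theorem for space quasiconformal mappings, its development and related open problems, in *Quasiconformal space mappings*, Lecture Notes in Math. 1508, Springer, 1992.

[Z3] V. A. Zorich, Quasiconformal immersions of Riemannian manifolds and a Picard type theorem, *Funct. Anal. Appl.* 34 (2000), 188–196.

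[Z4] V. A. Zorich, Removable singularity of a quasi-conformal immersion, *Russian Math. Surveys* 56 (2001), 772–773.

[Z5] V. A. Zorich, A non-removable singularity of a quasi-conformal immersion, *Russian Math. Surveys* 64 (2009), 173–174.
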